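# Growth Bounds and Needle Crossover in Anisotropic Diffusion Limited Aggregation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study two-dimensional diffusion limited aggregation grown by iterated conformal maps, with attachment angles weighted by $|\cos(m\theta/2)|^k$. Simulations and scaling arguments have suggested that its mass-radius dimension is at least $3/2$ and tends to $3/2$ at large $k$. We prove that for every fixed $(m,k)$ the radius of an $N$-particle cluster lies almost surely between $N^{1/2-o(1)}$ and $N^{2/3+o(1)}$. The proof uses no regularization and no cutoff on particle sizes. It also gives Kesten's bound for the original isotropic Hastings–Levitov model, which appears to be new. For $m=1,2$ we prove, uniformly in $k\ge1$, that the radius lies between $\min(N,\sqrt{kN})$ and $\min(N,k^{1/3}N^{2/3})$, up to factors $N^{o(1)}$. The effective dimension of a finite cluster therefore does not saturate at $3/2$. It falls to $1$, and the needle regime ends at $N=k^{1+o(1)}$.

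## I. Introduction

Diffusion limited aggregation (DLA) [1] is the standard model of fractal growth in a Laplacian field, but little has been proved about it. On the square lattice, the best bound on the radius of an $N$-particle cluster is still Kesten's $O(N^{2/3})$ [2], which corresponds to a dimension $D\ge 3/2$. Losev and Smirnov [3] gave another proof and extended the estimate to dielectric breakdown.

Off the lattice, clusters can be grown by the iterated conformal maps of Hastings and Levitov [4,5]. This algorithm fixes the size of a particle only to first order, through a derivative evaluated on a rough boundary. Stepanov and Levitov [6] observed a power-law tail of exceptionally large particles and warned that these might affect the scaling of the radius. Kesten's argument needs particles of bounded size, so it does not apply directly. Rigorous work has instead changed the growth rule, either omitting the derivative [7–9] or regularizing it [10–12]. The closest results are the Kesten-type estimate of Carleson and Makarov for a deterministic regularized flow [10], and the capacity estimates of Rohde and Zinsmeister for a regularized random model [11]. We know of no corresponding upper bound for the algorithm that is actually simulated.

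The value $3/2$ also appears in the wedge argument of Ball *et al.* for anisotropic growth [13]. Popescu, Hentschel and Family [14] introduced $m$ preferred directions, of strength $k$, into the conformal algorithm. From simulations and a wedge argument they proposed that the effective dimension is bounded below by $3/2$, and that for large $k$

$$\frac{D-1}{2D-3}\propto m\sqrt k .\tag{1}$$

Here we prove the bound $3/2$ for their model as $N\to\infty$, for all $m$ and $k$. The main new step is to control the distortion of the particles. For $m=1,2$ we then obtain bounds uniform in $k$, which show that Eq. (1) fails for finite clusters at strong anisotropy.

Section II defines the model and collects the estimates that we need. Section III states and proves the results, and Section IV describes what remains open.

## II. Model and Theoretical Background

Let $\Phi^{(n)}$ map $|\omega|>1$ onto the exterior of the $n$-particle cluster. We measure lengths in units of the nominal particle size $\sqrt{\lambda_0}\le1$ and set $\Psi_n(z)=\lambda_0^{-1/2}\Phi^{(n)}(e^{-iz})$, where $z=x+iy$ and $y\ge0$. The algorithm of Refs. [4,14] starts from $\Psi_0=R_0e^{-iz}$, with $R_0=\lambda_0^{-1/2}$, and reads

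$$\Psi_n=\Psi_{n-1}\circ f_n,\qquad f_n(z)=\theta_n+f(z-\theta_n;\lambda_n),\qquad \lambda_n=|\Psi_{n-1}'(\theta_n)|^{-2},\tag{2}$$

$$f(z;\lambda)=(1-a)z+aS(z),\qquad \cos(S/2)=\sqrt{1+\lambda}\,\cos(z/2).\tag{3}$$

Here $S$ is the periodic slit map of the upper half-plane, and $0<a<1$ sets the shape of the bump ($a=0.66$ in Ref. [14]). As in Ref. [14], the radius is measured by the first Laurent coefficient:

$$R_n=R_0\prod_{j=1}^n(1+\lambda_j)^a,\qquad R_n\le\max_x|\Psi_n(x)|\le4R_n .$$

The effective dimension is $D_N=\ln N/\ln R_N$.

We allow two kinds of angular density $G$.

- **(A)** The $\theta_n$ are independent, with $G\propto|\cos(m\theta/2)|^k$, $m\ge1$ and $k\ge0$. This is the model of Ref. [14].
- **(B)** The conditional density of $\theta_n$, given the past, lies between two positive constants. This includes isotropic growth, and any real-space angular weight bounded away from $0$ and $\infty$. In formulas we then put $k=0$ and $m=1$.

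Write $\kappa=1+k$ and $\sigma_0=1/(m\sqrt\kappa)$. In both cases $G\le C\sqrt\kappa$, and $G\ge c/\sigma_0$ on $[-\sigma_0,\sigma_0]$. Positive constants $c,C$ may depend on $a$, $\lambda_0$, $m$ and the bounds in (B), but never on $k$, $n$ or $N$. The symbol $\asymp$ means equality up to such constants.

*The bump.* Put $b=\sqrt\lambda$ and $s=2\arctan b\le2b$. For $|x|<s$ we have $f(x)=(1-a)x+iah(x)$, where $\cosh(h/2)=\cos(x/2)/\cos(s/2)$ and $h\le2b$. The bump thus covers the *base* $|x|\le(1-a)s$. Differentiating Eq. (3) gives

$$S'^2-1=\frac{\lambda}{\sin^2(S/2)}=\frac{\sin^2(s/2)}{\sin\frac{z-s}2\sin\frac{z+s}2}=\frac b2\Big[\cot\frac{z-s}2-\cot\frac{z+s}2\Big].$$

For $|x|<s$, these three expressions yield, in order,

$$|f'(x)|\asymp\frac b{\sinh(h/2)},\qquad |f'(x+iy)|\le C|f'(x)|,\qquad |f'(x+iy)|^2\le1+b\coth\frac y2 .\tag{4}$$

The preimages of the cluster's corners divide the real line, modulo $2\pi$, into open *arcs*. Each arc belongs to one particle or to the seed. A new particle creates one arc, destroys the arcs inside its base, and splits at most one arc, namely the one containing $\theta_n$. Corners are almost surely never hit, and "boundary point" will mean a point of an arc.

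*Distortion.* Define

$$\ell_n(z)=1/|\Psi_n'(z)|,\qquad r_n(z)=y/\ell_n(z),$$

so that $\lambda_{n+1}=\ell_n(\theta_{n+1})^2$. A normalized univalent map $g$ of $|\omega|>1$ satisfies $1-|\omega|^{-2}\le|g'|\le(1-|\omega|^{-2})^{-1}$ [15]. Hence

$$r_n(z)\ge2R_ny^2,\qquad\text{and}\qquad \ell_n(z)\ge cy/R_n\ \text{ if } y\le1.\tag{5}$$

Since $\Psi_n$ is univalent in vertical strips of width $2\pi$, Koebe's theorems apply at heights $y\le3$. They give $|\Psi_n''/\Psi_n'|\le4/y$, so $\ell_n$ changes by a bounded factor over a bounded hyperbolic distance. They show that $r_n(z)$ is at most four times the distance from $\Psi_n(z)$ to the cluster. For $y\le y'\le3$ they also give

$$\frac12\Big(\frac y{y'}\Big)^3\le\frac{\ell_n(x+iy)}{\ell_n(x+iy')}\le\frac{8y'}y .\tag{6}$$

For $y\le1$ we have

$$\frac1{2y}\int_{x-y}^{x+y}\ln\ell_n(u)\,du\ge\ln\ell_n(x+iy)-C .\tag{7}$$

To see this, apply Cauchy's theorem to $\ln[\Psi_n'/\Psi_n'(x+iy)]$ on the rectangle of height $y$ over the interval. At height $v$ this function has modulus at most $C[1+\ln(y/v)]$, and its singularities on the real line are logarithmic.

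*Barriers.* We use the following result [16, Corollary 4.18]. If $g$ is univalent in the unit disk and $I$ is a boundary arc, then some radius ending in $I$ has an image of length at most $C(|I|)\,|g'(0)|$.

Let $\xi$ be real and $y\le1$. Apply this result to the two real sides of the half-annulus $2y<|z-\xi|<3y$. We obtain a curve $\Gamma(\xi,y)$ that crosses the half-annulus from one real side to the other and satisfies

$$\operatorname{length}\Psi_n(\Gamma)\le Cr_n(\xi+iy),\qquad\text{hence}\qquad \sup_\Gamma r_n\le Cr_n(\xi+iy).\tag{8}$$

We call $\Gamma$ a *barrier*.

*Compositions.* The map $\psi=f_{j+1}\circ\dots\circ f_n$ sends the half-plane into itself, and $\psi(z)/z\to1$ at $i\infty$. Its Nevanlinna representation gives a measure $\mu\ge0$ with

$$\psi'(z)=1+\int\frac{d\mu(u)}{(u-z)^2},\qquad \frac{\operatorname{Im}\psi(z)}y=1+\int\frac{d\mu(u)}{|u-z|^2}.\tag{9}$$

In particular $r_n(z)\le r_j(\psi(z))$. On an interval where $\psi$ is real, $\mu$ has no mass. There $\psi'$ is convex, $\psi'\ge1$, and $|\psi'(x+iy)|\le\psi'(x)$. It follows that arcs never lengthen.

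## III. Results and Discussion

Let $\Delta_N=\exp[20(\ln N)^{2/3}]$, which is $N^{o(1)}$.

**Theorem 1.** *Fix $0<a<1$ and an angular law of type (A) or (B). Almost surely, for all large $N$,*

$$\Delta_N^{-1}N^{1/2}\le R_N\le\Delta_NN^{2/3}.\tag{10}$$

*Hence $3/2\le\liminf D_N\le\limsup D_N\le2$. Moreover, for all large $N$, the $N$th particle is cut off from infinity by the previous cluster together with a curve of length at most $\Delta_N$.*

The last statement accounts for the large particles of Ref. [6]. They can fill cavities behind short openings, but they cannot protrude far.

**Theorem 2.** *Consider model (A) with $m\in\{1,2\}$ and $1/2\le a<1$. There is an $N_0$ such that, for every $N\ge N_0$ and every $k\ge0$, with probability at least $1-N^{-2}$,*

$$\Delta_N^{-1}\min\{N,(\kappa N)^{1/2}\}\le R_N\le\Delta_N\min\{N,\kappa^{1/3}N^{2/3}\}.\tag{11}$$

For $k=N^\alpha$ with $0\le\alpha\le1$, this gives

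$$\frac3{2+\alpha}-o(1)\le D_N\le\frac2{1+\alpha}+o(1),\tag{12}$$

while $D_N\to1$ for $\alpha\ge1$. Thus the needle regime ends at $N=k^{1+o(1)}$. For $0<\alpha<1$ the effective dimension is strictly between $1$ and $2$. For $\alpha>1/3$ it is below $3/2$, contrary to Eq. (1).

We now give the proofs. Fix a large $N$ and put

$$L=\ln N,\qquad \epsilon=\exp(-L^{2/3}).$$

Averages conditional on the first $n$ particles are written $\langle\cdot\rangle_n$.

For $K\ge1$, call a boundary point $x$ **$K$-regular** at time $n$ if there is a height $y\in(0,1]$ with

$$r_n(x+iy)\le K,\qquad \ell_n(x)\le Ky .\tag{13}$$

This condition excludes spikes much sharper than a particle. By Eq. (6), a height $y\le3$ serves equally well, at the cost of a constant factor in $K$. The seed is $3$-regular, with $y=1/R_0$. If $\theta_{n+1}$ is $K$-regular, Eq. (5) gives

$$y\le\sqrt{K/R_n},\qquad\lambda_{n+1}\le K^3/R_n,\qquad R_{n+1}\le R_n+K^3 .\tag{14}$$

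***Step 1. Later growth preserves regularity.*** Let $x$ be a boundary point at time $n$ that was already present at time $j$, so that $\psi$ is real near $x$. Suppose $|\psi(x)-\xi|\le y\le1$.

The curve $v\mapsto\psi(x+iv)$ meets the barrier $\Gamma(\xi,y)$ of $\Psi_j$ at some $v=Y\le3$. To get there it travels a distance at least $y$, at speed at most $\psi'(x)$. Therefore

$$Y\psi'(x)\ge y,\qquad r_n(x+iY)\le Cr_j(\xi+iy).\tag{15}$$

Take $\xi=\psi(x)$ and use $\ell_n(x)=\ell_j(\xi)/\psi'(x)$. A $K$-regular point then stays $CK$-regular for as long as it is exposed. The constant does not depend on the elapsed time.

***Step 2. Regularity of a new particle.*** For a particle attached at $\theta=\theta_n$, define

$$t=\min(1,2b),\qquad d=r_{n-1}(\theta+it).$$

We call $d$ its *thickness*. We claim that:

1. Every point of the new arc is $C\max(1,1/d)$-regular.
2. Every such point is also $CK$-regular, if all old boundary points in $[\theta-t,\theta+t]$ were $K$-regular.

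Take $\theta=0$, and write $\ell,r$ for the functions at time $n-1$. Let $|x|<s$ and $w=f(x)=u+iv$.

Suppose first that $r(w)\ge1$. Then $\ell(w)\le\min(v,1)$, by Eq. (5). Put $Y=c\,\ell(w)/|f'(x)|=c\,\ell_n(x)$. For small $c$, Eq. (4) shows that $Y\le 1$ and $|f(x+iY)-w|\le\ell(w)/2$. Koebe's theorem gives $r_n(x+iY)\le C$, so $x$ is $C$-regular.

Now suppose that $r(w)<1$. Then $v<1$, so $v\le t$. For any $v'\in[v,1]$, follow $f(x+iy)$ until it meets the barrier $\Gamma(u,v')$, at $y=Y\le3$. The last bound in Eq. (4) gives $v'\le C(Y+\sqrt{bY})$. Hence

$$Y\ge c\min(v',v'^2/b),\qquad r_n(x+iY)\le Cr(u+iv').\tag{16}$$

The first bound in Eq. (4), followed by Eq. (6), gives

$$\ell_n(x)\le C\,\ell(w)\,v/b\le C\,\ell(u+iv')\,v'/b .\tag{17}$$

If $r(u+iv')=1$ for some $v'\in[v,t]$, these two equations show that $x$ is $C$-regular.

Otherwise $r(u+it)<1$. This forces $t<1$, so $t=2b\ge|u|$, and Eq. (17) becomes $\ell_n(x)\le C\ell(it)=Ct/d$. Equation (16) with $v'=t$ proves the first claim.

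For the second claim, Eq. (7) provides a boundary point $x'\in[-t,t]$ with $\ell(it)\le C\ell(x')$. Let $y$ be the height in Eq. (13) for $x'$, so that $\ell_n(x)\le CKy$. Equation (16) with $v'=\max(t,y)$ gives $Y\ge cy$ and $r_n(x+iY)\le CK$, as required.

***Step 3. Chains of thin particles are short.*** Steps 1 and 2 show that a spike can be built only by a chain of particles of small thickness. We show that such a chain is far more likely to be buried than extended.

Call a particle *thin* if $d<\epsilon$. Give label $0$ to the seed and to every particle that is not thin. Give a thin particle the label $q+1$, where $q$ is the largest label of an arc meeting $[\theta-t,\theta+t]$. By Steps 1 and 2, an arc with label $q$ is always $C^{q+1}/\epsilon$-regular. As long as no label exceeds $50L^{1/3}$, all boundary points are therefore $K$-regular with

$$K=\epsilon^{-2}.$$

We keep this value of $K$ from now on.

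Call a thin particle *premature* if it is attached while $R_n<\epsilon^{1/20}k$. There are none if $k\le\epsilon^{-1/20}$, and Step 7 will exclude them in the setting of Theorem 2. Stop the process when a premature particle or a label above $50L^{1/3}$ first appears. If positive labels are present before that time, then $R_n\ge\epsilon^{1/20}k$, and Eq. (14) implies $k\le N^2$.

Let $A$ be an arc with positive label and midpoint $x$. Let $Y$ be the largest $y\le3$ with $r_n(x+iy)\le C_1\epsilon$, where $C_1$ is a sufficiently large constant. Then

$$|A|/2\le Y\le C\sqrt{\epsilon/R_n}.\tag{18}$$

The upper bound follows from Eq. (5). For the lower bound, let $A$ belong to the thin particle $j$. The point $f_j(\theta_j+it)$ lies above $\theta_j$ at a height $\asymp t$, so $r_j(\theta_j+it)\le C\epsilon$. Also $\psi(A)\subset[\theta_j-t,\theta_j+t]$, and convexity gives $|A|\psi'(x)\le2t$. Equation (15) now supplies an admissible height of at least $|A|/2$.

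The next particle can split $A$, or take its label from $A$, only if it lands in

$$U=[x-3Y,x+3Y].$$

Indeed, both events require $|\theta-x|\le t+|A|/2$, and splitting requires $\theta\in A$. If $t<|A|$, the assertion follows from Eq. (18). If $t\ge|A|$ and the particle is thin, then $r_n(x+it)\le C_1\epsilon$, so $t\le Y$.

Next we find a much larger set of angles that bury $A$. Assume for now that $Y\ge N^{-5}$, and put $Y'=\epsilon^{-1/4}Y$ and $I=[x-Y',x+Y']$. By Eq. (18), $Y'\le\epsilon^{1/5}\kappa^{-1/2}$.

Equation (6) gives $r_n(x+iY')\le C\epsilon^{1/2}$. By Eq. (7), the mean of $\ln(\ell_n/Y')$ over $I$ is then at least $\frac12L^{2/3}-C$. Its maximum is at most $6L$, because $\ell_n\le K$. Consequently the set

$$V=\{\theta\in I:\ \ell_n(\theta)\ge\epsilon^{-1/4}Y'\}$$

has length at least $|I|/L$. A particle landing in $V$ has a base of half-width greater than $2Y'$, so it destroys $A$.

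Let $\nu$ be the conditional law of the next angle. We claim that

$$\nu(U)\le\epsilon^{1/6}\nu(V)+N^{-3}.\tag{19}$$

If $Y<N^{-5}$, this holds with $V$ empty, since $G\le CN$. Otherwise $|U|=3\epsilon^{1/4}|I|$, and it suffices to show that either $\nu(I)\le N^{-3}$ or $\nu(V)\ge\epsilon^{1/16}|I|\sup_IG$. This is immediate for (B). For (A), put $g=|\cos(m\theta/2)|$ and distinguish three cases.

- Let $k\le\sqrt L$. Since $g$ is comparable to the distance from its zero set, $g\ge(c/L)\max_Ig$ on half of $V$. Thus $\nu(V)\ge(c/L)^{k+1}|I|\max_IG$, which is enough.
- Let $k>\sqrt L$ and $\max_Ig^k\le N^{-4}$. Then $\nu(I)\le C\sqrt\kappa\,Y'N^{-4}\le N^{-3}$.
- Otherwise $g\ge e^{-4L/k}$ somewhere on $I$, and $|g'|\le C\sqrt{L/k}$ throughout $I$. The relative variation of $g$ on $I$ is at most $Ce^{4\sqrt L}\sqrt L\,\epsilon^{1/5}/k\le1/k$. Hence $G$ varies on $I$ by a bounded factor, which is again enough.

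Finally, put $T=\epsilon^{-1/8}$ and $Z_n=\sum_AT^{\operatorname{label}(A)}$, summed over arcs with positive label. A new label $1$ contributes $T$. Counting new higher labels, splittings and burials, we obtain from Eq. (19)

$$\langle Z_{n+1}-Z_n\rangle_n\le T+\sum_AT^{\operatorname{label}(A)}\big[(T+1)\nu(U_A)-\nu(V_A)\big]\le T+\frac{Z_n}N .$$

The stopped process therefore has mean at most $3NT$ at time $N$. A label above $50L^{1/3}$ would make $Z>N^6$. By Markov's inequality, *outside an event of probability $N^{-3}$, either a premature particle occurs or all boundary points are $K$-regular up to time $N$.*

***Step 4. The upper bound.*** We can now adapt Kesten's counting of chains [2]. Suppose that regularity holds and $R_{n-1}\ge K^4$. Let $y$ be the height in Eq. (13) for $\theta_n$. By Eq. (14), $2b\le2Ky\le1$, so the bump lies under the barrier $\Gamma(\theta_n,2Ky)$. By Eqs. (6) and (8), the image of this barrier has length at most $CK^3$. This is the enclosing curve of Theorem 1.

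The maximum principle under the barrier gives

$$\max_{\text{new arc}}|\Psi_n|\le\max_{|x-\theta_n|\le6Ky}|\Psi_{n-1}(x)|+CK^3 .\tag{20}$$

Put $\rho=K^4\kappa^{1/3}N^{2/3}$ and $\delta=6K^{3/2}\rho^{-1/2}$. Consider the first time at which $R_n\ge\rho$, if there is one. By Eq. (14), the cluster then lies within radius $8\rho$. Assign generation $0$ to its arcs. Give each later particle a generation one higher than the largest generation within distance $\delta$ of its angle. By Eq. (20), an arc of generation $q$ lies within radius $8\rho+CK^3q$.

An arc of positive generation has length at most $\delta$. The next angle falls within $\delta$ of it with probability at most $P=C\delta\sqrt\kappa$. Let $W_n=\sum_A2^{\operatorname{gen}(A)}$ over these arcs, and set $W_n=0$ once regularity has failed. Allowing for splittings,

$$\langle W_{n+1}\rangle_n\le(1+3P)W_n+2,\qquad\text{so}\qquad\langle W_N\rangle\le2Ne^{3PN}.$$

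Outside an event of probability $N^{-3}$, all generations at time $N$ are thus at most $C(PN+L)\le C\kappa^{1/3}N^{2/3}$. Together with Eq. (14), this gives

$$R_N\le C\min\{K^3N,\ K^4\kappa^{1/3}N^{2/3}\}.\tag{21}$$

***Step 5. The lower bound.*** The function $\ln(1+e^{2u})$ is increasing and convex. Jensen's inequality on $[-\sigma_0,\sigma_0]$ and Eq. (7) give

$$\langle\ln(1+\lambda_{n+1})\rangle_n\ge c\ln[1+c\,\ell_n(i\sigma_0)^2].$$

Fix $\beta>0$. We claim that, given regularity and outside an event of probability $N^{-3}$,

$$\ell_n(i\sigma_0)\ge\beta/R_n\ \text{ for } N/2\le n<N\quad\Longrightarrow\quad R_N\ge\epsilon\beta\sqrt N .\tag{22}$$

Put $X_n=\min(\lambda_n,1)$. Since $\lambda_n\le K^2$, we have $\ln(1+\lambda_n)\le LX_n$. If Eq. (22) failed, we would therefore have $\sum_{n<N}\langle X_{n+1}\rangle_n\ge c/(L\epsilon^2)$.

Because $0\le X_n\le1$, the process $\exp\sum(\frac12\langle X_{n+1}\rangle_n-X_{n+1})$ is a supermartingale. It exceeds $N^3$ at time $N$ with probability at most $N^{-3}$. Outside that event we would obtain $\ln R_N\ge c\sum X_n\ge c/\epsilon$, contradicting Eq. (14). This proves the claim.

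By Eq. (5) we may always take $\beta=c\sigma_0$. For $k\le\epsilon^{-1/20}$, Steps 3–5 thus prove Eq. (11) for every $m$ and every $a<1$, with failure probability $O(N^{-3})$. Any fixed $k$ lies in this range for large $N$. Equations (21) and (22) and the Borel–Cantelli lemma complete the proof of Theorem 1. ∎

***Step 6. The map near a preferred direction.*** It remains to treat $k>\epsilon^{-1/20}$, with $m\le2$ and $a\ge1/2$. Put $k'=\min(k,N^2)$ and $\sigma=C_2\sqrt{L/k'}$, with $C_2$ large. Outside an event of probability $2N^{-3}$, two things hold up to time $N$. Every angle is within $\sigma$ of a peak of $G$, and each peak receives a particle in every $10L$ consecutive steps. We work on this event. Let $p\in\pi\mathbb Z$ be a peak.

We need two deterministic estimates. The first holds if $\lambda_j\le B^2/R_{j-1}$ for all $1\le j\le n$, with $B\ge1$:

$$\ell_n(p+iy_*)\ge\frac c{R_ny_*},\qquad y_*=\min\{1,\ \sigma+BLR_n^{-1/2}\}.\tag{23}$$

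For $y_*=1$ this is Eq. (5). For $y_*<1$ we use the reverse Loewner flow, which Ref. [17] also uses to compare a cluster with a slit. The map $f_1\circ\dots\circ f_n$ is the flow of

$$\dot z=-\cot\frac{z-\xi(\tau)}2,\qquad 0\le\tau\le\ln(R_n/R_0),$$

obtained by tracing the boundary of each bump from one foot to the other.

If $s_j\le1$, the driving point $\xi$ for bump $j$ stays within $s_j$ of $\theta_j$. This is because, during the tracing, the images of the two feet move away from $\xi$ and end at $\theta_j\pm s_j$. In all cases $|\sin\xi|\le\min(1,\sigma+s_j)$. Moreover $R_j\le2R_{j-1}$ if $\lambda_j\le1$, and $R_j\le2B^2$ otherwise. Hence

$$|\sin\xi(\tau)|\le\sigma+3Be^{\tau/2}R_n^{-1/2}.$$

Start at $z(0)=p+iy_*$, and let $z'=\partial z(\tau)/\partial z(0)$ and $Q=e^{-\tau}z'\sin z$. Direct differentiation gives

$$\frac{d\ln Q}{d\tau}=\frac{\sin\xi}{\sin z\,[1-\cos(z-\xi)]},\qquad \dot y=\frac{\sinh y}{|1-\cos(z-\xi)|}\ge\tanh\frac y2 .$$

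The second relation implies $e^{\tau/2}\le\sinh(y/2)/\sinh(y_*/2)$. The total change of $\ln Q$ is therefore at most

$$\int\frac{|\sin\xi|}{\sinh^2y}\,dy\le\frac\sigma{y_*}+\frac{CB\ln(2/y_*)}{y_*\sqrt{R_n}}\le C .$$

At the final time $\sinh(y/2)\ge L/(2\sqrt{R_0})\ge1$, so $|\sin z|\asymp e^y$. Thus $|\Psi_n'(p+iy_*)|=R_0e^y|z'|\asymp R_ny_*$, which proves Eq. (23).

The second estimate holds whenever $R_n\le N^2$, with no assumption on the $\lambda_j$:

$$\ell_n(p+iy)\le C\,\ell_n(p+i\sigma L)\qquad(\sigma L\le y\le1).\tag{24}$$

Suppose first that all angles are exactly in $\pi\mathbb Z$. Each $f_j$ then acts on the line above $p$ by $y\mapsto\eta=(1-a)y+aH(y)$. For a bump at $p$, $\cosh(H/2)=\sqrt{1+\lambda}\cosh(y/2)$. For a bump opposite to $p$, the same relation holds with $\sinh$.

In both cases $H''=\frac12\chi(1-H'^2)$. In the first, $\chi=\coth(H/2)$ and $H'\le1$. In the second, $\chi=\tanh(H/2)$ and $H'\ge1$. Therefore

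$$\eta''+\eta'(\eta'-1)=a(1-H')\big[\tfrac12\chi(1+H')-\eta'\big]\ge a\big(a-\tfrac12\big)(1-H')^2\ge0 .$$

This says that $e^\eta$ is a convex increasing function of $e^y$. The property is preserved under composition, so $\ell_n(p+iy)$ decreases with $y$.

Now move the angles linearly, in unit time, to their true positions, keeping the $\lambda_j$ fixed. Let $z_n=p+iy$, $z_{j-1}=f_j(z_j)$ and $y_j=\operatorname{Im}z_j$, and let a dot denote the derivative along this motion. Then $\dot z_{j-1}=f_j'\dot z_j+(1-f_j')\dot\theta_j$, and Eq. (9) gives

$$\frac{|\dot z_{j-1}|}{y_{j-1}}\le\frac{|\dot z_j|}{y_j}+\sigma\Big(\frac1{y_j}-\frac1{y_{j-1}}\Big),\qquad\text{so}\qquad|\dot z_j|+\sigma\le\frac{\sigma y_j}y .$$

Also $y_j|f_j''/f_j'|\le C\ln(y_{j-1}/y_j)$. This follows from Eq. (9) if $y_{j-1}\le\frac32y_j$, and from Koebe's theorem otherwise. Finally $y_0\le CL$, since $R_0e^{y_0}=|\Psi_n(z_n)|\le CR_n$.

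By the chain rule, $\ln\ell_n(p+iy)$ changes by at most $C(\sigma/y)[y_0+\ln(y_0/y)]$. This is bounded for $y\ge\sigma L$, which proves Eq. (24).

***Step 7. The needle regime.*** We show by induction that, while $R_n\le\epsilon^{1/20}k'$, particle $n+1$ satisfies

$$d\ge c_0,\qquad\lambda_{n+1}\ge1/(L^3R_n),\tag{25}$$

with a constant $c_0>0$. Assume this for all earlier particles. Steps 1 and 2 and Eq. (14) give $\lambda_j\le B^2/R_{j-1}$ with a constant $B$.

Let $p$ be the peak nearest to $\theta_{n+1}$. Let $j\le n$ be the last particle attached near $p$, with $j=0$ if there is none. Then $n-j\le10L$, so $R_n/R_j\le CL$.

Each map $f_i$ with $j<i\le n$ fixes the point opposite to $\theta_i$, which is within $\sigma$ of $p$. By Eq. (3), it continues univalently to a disk of fixed radius about that point, with $|f_i'-1|\le C\lambda_i$. Since $\prod_i(1+C\lambda_i)\le(R_n/R_j)^C$, the composition of these maps is univalent on $|z-p|<2\sigma L$, with image within $L^C\sigma$ of $p$.

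If $j\ge1$, Eq. (25) gives $s_j\ge cL^{-3/2}\epsilon^{-1/40}/\sqrt{k'}\gg L^C\sigma$. Because $a<1$ and $h'(0)=0$, the map $f_j$ continues univalently to $|z-\theta_j|<cs_j$. It sends this disk into the upper half-plane, near the top of the bump. Hence $\Psi_n$ continues univalently to $|z-p|<2\sigma L$. The same is true if $j=0$.

Koebe's theorem on this disk and Eq. (24) now give

$$\sqrt{\lambda_{n+1}}\ge c\,\ell_n(p+i\sigma L)\ge c\,\ell_n(p+iy)\qquad(\sigma L\le y\le1),$$

with constants independent of $B$ and $c_0$. Taking $y=y_*$ and using Eq. (23), we find $\lambda_{n+1}\ge c/(B^2L^2R_n)$. This is the second part of Eq. (25), and it implies $t\ge\sigma L$. Taking $y=t$ then gives $d\ge c_0$ when $t=2b$. When $t=1$, Eq. (5) gives $d\ge2$. The induction is complete.

There are consequently no premature particles. (If $k>N^2$, the induction covers all $n<N$, because $R_n\le CN$.) Step 3 therefore applies, and Eq. (21) gives the upper bound in Eq. (11).

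For the lower bound, Eq. (25) gives $R_{n+1}-R_n\ge c/L^3$ during the needle regime. Thus

$$R_n\ge\min\{cn/L^3,\ \epsilon^{1/20}k'\}.$$

If $k\ge N$, this yields $R_N\ge\epsilon N$. If $k<N$, it yields $R_n\ge\epsilon^{1/20}k$ for $n\ge N/2$. In that case apply Eq. (23) with $B=K^{3/2}$, for which $\sigma_0\le y_*\le\epsilon^{-4}\sigma_0$. Equation (6) gives $\ell_n(i\sigma_0)\ge c\epsilon^{16}\sqrt\kappa/R_n$, and Eq. (22) gives $R_N\ge\epsilon^{18}\sqrt{\kappa N}$. The excluded events have total probability $O(N^{-3})$. This proves Theorem 2. ∎

Equation (23) also shows where the wedge argument for Eq. (1) needs correction. That argument identifies the opening angle of an arm with the width $k^{-1/2}$ of a peak of $G$. Near a tip, however, the conformal map is quadratic. By Eqs. (8) and (23), the whole growth window $|\theta-p|\le\sigma$ lies behind a curve of length at most $\Delta_N(1+R_n/k)$. Beyond the needle regime, the relative size of the growth zone is therefore at most $N^{o(1)}/k$, rather than $1/\sqrt k$.

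## IV. Conclusions

We have proved that the mass-radius dimension of anisotropic conformal-map DLA lies asymptotically between $3/2$ and $2$, for every fixed $(m,k)$. The same holds for isotropic growth and for bounded real-space anisotropy. No regularization is needed, because structures much finer than a particle are buried before they can develop into spikes. For $m=1,2$ we have also shown that the limits of large mass and strong anisotropy do not commute. The effective dimension falls below $3/2$ once $k$ exceeds $N^{1/3}$ by a power of $N$, and it reaches $1$ at $k=N^{1+o(1)}$.

These results do not determine the dimension at fixed $k$, and they do not decide Eq. (1) when $N\to\infty$ is taken first. We have not computed $N_0$, so we make no quantitative comparison with simulations. Theorem 2 remains open for $m\ge3$, where the arms displace one another in the mathematical plane.

We end with a heuristic remark about that case. At a tip of a symmetric $m$-armed star, a particle has size $(mR)^{-1/2}$ in the mathematical plane. This matches the peak width $1/(m\sqrt k)$ when $R\sim mk$, that is, when $N\sim m^2k$. The collapse of the data in the variable $m\sqrt k$, found in Ref. [14] over a fixed range of $N$, may therefore reflect a finite-size crossover in $N/(m^2k)$.
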